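\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{A sharp extrinsic systolic inequality for twisted tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We improve Vasudevan's extrinsic systolic inequality for tori in $\R^3$, and show that the resulting bound is attained, up to a universal constant, by every flat torus with every marking. This answers a question of Guth. In particular, the largest extrinsic systole of an unknotted, $n$ times twisted isometric embedding of the square torus is of order $n^{-1/2}$. It was known to lie between $n^{-1}$ and $n^{-1/3}$.
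\end{abstract}

\maketitle

\section{Introduction}

By Loewner's inequality, a Riemannian torus of area $A$ carries a non-contractible loop of length at most a constant times $A^{1/2}$. If the torus lies in $\R^3$, a loop can also be measured by its diameter as a subset of $\R^3$. Vasudevan \cite{Vas25a} showed that twisting the embedding forces some non-contractible loop to have much smaller diameter than Loewner's inequality provides. In this paper we find the correct rate.

Let $T\subset\R^3$ be a $C^1$-embedded torus with the induced metric. For each side of $T$, the classes in $H_1(T)=H_1(T,\Z)$ that become trivial on that side form an infinite cyclic group. We call generators $u$ and $v$ of these two groups, taken in either order, a \emph{marking}. They form a basis of $H_1(T)$. For a primitive class $w$, we write
$$A=\area(T),\qquad \ell_w=\inf_{[\gamma]=w}\length(\gamma),\qquad D_w=\inf_{[\gamma]=w}\diam_{\R^3}\gamma,$$
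where $\gamma$ is a closed curve on $T$. (In \cite{Vas25a}, $\ell_w$ is denoted $\sys_w(T)$.) The \emph{extrinsic systole} $\sys_{\R^3}(T)$ is the infimal diameter of a ball in $\R^3$ containing a non-contractible loop of $T$. Thus $\sys_{\R^3}(T)\leq 2D_v\leq\ell_v$. The symbols $\lesssim$, $\gtrsim$ and $\sim$ hide universal constants.

Our starting point is the following inequality.

\begin{theorem}[{Vasudevan \cite[Theorem 1.3]{Vas25a}}]\label{old}
Every embedded torus satisfies
$$D_v\lesssim (A^2/\ell_u)^{1/3}+A/\ell_u.$$
\end{theorem}

To state our improvement, we need to say how $T$ is knotted. By Alexander's theorem, $T$ bounds a solid torus in $S^3=\R^3\cup\{\infty\}$. We call its core $K$ the \emph{knot of $T$}. Let $\lambda\in H_1(T)$ be the longitude, oriented like $K$, and let $\mu$ be the meridian, oriented to link $K$ positively. Up to sign and order, $u$ and $v$ are $\lambda$ and $\mu$. Let $\tau(K)\in\Z$ be the Ozsv\'ath--Szab\'o invariant \cite{OS03}. Its absolute value is at most the smooth slice genus of $K$, and hence at most the Seifert genus.

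\begin{definition}
The \emph{corrected class} $\hat u$ is $\lambda+2\tau(K)\mu$ if $v=\pm\mu$, and is $u$ if $v=\pm\lambda$.
\end{definition}

So $\hat u=\pm u$ whenever $K$ is slice, and in particular whenever $T$ is unknotted. Our main result is:

\begin{theorem}\label{main}
Every embedded torus satisfies
$$D_v\leq 35\left(\frac{A\,\ell_v}{\ell_{\hat u}}\right)^{1/2}.$$
\end{theorem}

We use it together with a second inequality. This one is essentially \cite[Theorem A.1]{Vas25a}, which adapts an argument of Pardon \cite{Par11}. It is stated there for $\sys_{\R^3}(T)$, so we prove the version for $D_v$ in Appendix \ref{appendix}.

\begin{theorem}\label{pardon}
Every embedded torus satisfies $D_v\leq 36A/\min\{\ell_u,\ell_v\}$.
\end{theorem}

\begin{remark}\label{compare}
Suppose $\hat u=\pm u$. Then these two theorems imply Theorem \ref{old}. This is clear if $\ell_u\leq\ell_v$. If $\ell_u\geq\ell_v$, put $\rho=A\ell_u/\ell_v^3$. Then
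$$(A\ell_v/\ell_u)^{1/2}=\rho^{-1/6}(A^2/\ell_u)^{1/3}\quad\text{and}\quad A/\ell_v=\rho^{1/3}(A^2/\ell_u)^{1/3}.$$
Theorem \ref{main} gains a power of $\rho$ in the highly twisted range $\rho>1$, where Theorem \ref{old} was the best available bound.
\end{remark}

\begin{remark}
The correction to $u$ is necessary. Berdnikov's knotted example \cite[Section A.1]{Vas25a} has $A\sim n$, $\ell_u\sim n^2$ and $D_v\sim\ell_v\sim1$. The correction also yields information when $u$ is short. If $T$ is the unit square torus with $u=(1,0)$ and meridian $v=(0,1)$, then $D_v\lesssim|\tau(K)|^{-1/2}$.
\end{remark}

Our second result is that no further inequality is missing. For an integer $g\geq0$, set
$$B_g=\begin{cases}
\min\left\{\ell_v,\ \dfrac{A}{\ell_u}\right\}&\text{if }\ell_u<\ell_v,\\[3ex]
\min\left\{\ell_v,\ \dfrac{A}{\ell_v},\ \left(\dfrac{A^2}{\ell_u}\right)^{1/3},\ \left(\dfrac{A\,\ell_v}{(\ell_u-2g\ell_v)_+}\right)^{1/2}\right\}&\text{if }\ell_u\geq\ell_v.
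\end{cases}$$
Here $x_+=\max\{x,0\}$, and the last term is infinite if its denominator vanishes.

\begin{theorem}\label{sharp}
Let $g\geq0$ be an integer. The following hold with constants independent of $g$.
\begin{enumerate}
\item Every embedded torus with $|\tau(K)|\leq g$ satisfies $D_v\lesssim B_g$.
\item Let $T$ be any flat torus and $u,v$ any basis of $H_1(T)$. Then $T$ has a $C^1$-isometric embedding in $\R^3$ with marking $u,v$, whose knot has Seifert genus at most $g$, such that $D_v\gtrsim B_g$. If $\ell_u\geq\ell_v$, it also satisfies $\sys_{\R^3}(T)\gtrsim B_g$.
\end{enumerate}
\end{theorem}

Guth asked for the best bound on the extrinsic systole of an unknotted isometric embedding of $\R^2/\Z^2$, in terms of the matrix in $SL_2(\Z)$ that records the marking \cite[Question A.2]{Vas25a}. The case $g=0$ answers this for every matrix, up to a universal constant.

\begin{corollary}\label{guth}
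Let $u,v$ be a basis of $\Z^2$ with $|u|\geq|v|$. Over all unknotted $C^1$-isometric embeddings of $T=\R^2/\Z^2$ with marking $u,v$,
$$\sup\,\sys_{\R^3}(T)\sim\min\left\{\frac1{|v|},\ \left(\frac{|v|}{|u|}\right)^{1/2}\right\}.$$
\end{corollary}

\begin{example}
The square torus twisted $n\geq1$ times has $u=(1,-n)$ and $v=(0,1)$. For unknotted embeddings, \cite{Vas25a} places the supremum between $n^{-1}$ and $n^{-1/3}$ and leaves its order open. By Corollary \ref{guth}, the order is $n^{-1/2}$, so neither bound was sharp. If knots of genus at most $g$ are allowed, Theorem \ref{sharp} gives
$$\sup\,\sys_{\R^3}(T)\sim\left(n^{2/3}+(n-2g)_+\right)^{-1/2}.$$
Thus the order $n^{-1/3}$ is reached exactly when $2g\geq n-O(n^{2/3})$.
\end{example}

\subsection{Earlier work and ideas in the proof of Theorem \ref{main}}

We keep the framework of \cite{Vas25a}, in which $T$ is intersected with a randomly translated cubical lattice $X$. If no cube contains a representative of $v$, then the $2$-skeleton $X^2$ contains a simple closed curve $\omega\subset T$ that has nonzero intersection number with $v$. Let $N$ be the number of points in which $T$ meets the $1$-skeleton. Vasudevan fills $\omega$ by a $2$-chain of multiplicity $\lesssim N$. This allows $T$ to twist about $N^2$ times around $\omega$, and in Berdnikov's example it does.

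Our observation is that twisting in excess of $N$ must be paid for by knotting. We show that the boundary of an annular neighborhood of $\omega$ in $T$ has braid index $\lesssim N$. Bennequin-type inequalities then determine the twisting from $\tau(K)$, up to an error that is linear in $N$.

The braid index bound builds on Diao's theorem \cite{Dia20} that the braid index of a link in the $1$-skeleton of the cubical lattice is at most its length. From that paper we take the idea of redrawing stacked arcs so that they turn coherently, and then counting Seifert circles. Here the link lies in the $2$-skeleton, and its length plays no role. Braid indices of oppositely oriented parallel curves have also been used before; see for example \cite{DM24}.

For the lower bounds, we use a narrow annulus around a very long closed geodesic of the flat torus. We map it to a fin that winds many times around a circle. The rest of the torus goes to a very thin neighborhood of that circle, where twisting costs almost nothing. The knotted version uses torus knots, as Berdnikov's example does.

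\subsection{Relation to knot distortion}

Theorem \ref{old} was motivated by Gromov's knot distortion \cite{Gro83,Par11,Vas25b}, and in particular by the question of whether the distortion of $T_{2,q}$ is unbounded. Our argument needs control on the area of a surface, which a distortion bound does not directly supply. We do not address that question.

\section{A variant of Theorem \ref{main}}\label{variant section}

Let $X$ be a cubical lattice in $\R^3$, viewed as a CW complex with skeleta $X^i$. A smooth torus is \emph{transverse to $X$} if it is transverse to every cell. In that case it misses $X^0$, and $T\cap X^2$ is a union of circles and a finite $4$-valent graph with vertex set $T\cap X^1$.

\begin{theorem}\label{variant}
Let $T$ be a smooth torus transverse to $X$. If no $3$-cell of $X$ contains a closed curve on $T$ representing $v$, then
$$\ell_{\hat u}\leq\length(T\cap X^2)+32\,|T\cap X^1|\,\ell_v.$$
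\end{theorem}

\subsection{Proof of Theorem \ref{main}}

We may assume that $T$ is smooth. Indeed, a $C^1$-small perturbation preserves the isotopy class of the embedding, and changes $A$, $\ell_w$ and $D_w$ arbitrarily little. The next lemma is \cite[Lemma 2.2]{Vas25a}, rescaled.

\begin{lemma}\label{translation}
For each $r>0$, $T$ is transverse to some cubical lattice $X$ of side $r$ with
$$\length(T\cap X^2)\leq 9A/r\quad\text{and}\quad|T\cap X^1|\leq 9A/r^2.$$
\end{lemma}

\begin{proof}
Translate a fixed lattice by a uniformly random vector in $[0,r]^3$. By Sard's theorem, transversality holds almost surely. By the coarea formula, each of the three families of planes meets $T$ in expected length at most $A/r$. By the area formula, each of the three families of lines meets $T$ in at most $A/r^2$ points on average. So each of the two required bounds fails with probability at most $1/3$.
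\end{proof}

We may assume $D_v>0$. Apply Lemma \ref{translation} with $r=D_v/2$. The $3$-cells have diameter $\sqrt3\,r<D_v$, so none contains a representative of $v$. By Theorem \ref{variant} and the inequality $D_v\leq\ell_v/2$,
$$\ell_{\hat u}\leq\frac{18A}{D_v}+\frac{1152A\,\ell_v}{D_v^2}\leq\frac{1161A\,\ell_v}{D_v^2}.$$
Since $1161<35^2$, Theorem \ref{main} follows.

\subsection{Roadmap to prove Theorem \ref{variant}}

We will find a simple closed curve $\omega\subset T\cap X^2$ in a class $a\hat u+bv$ with $a\neq0$ and $|b|\leq32|T\cap X^1|$. Subtracting $b$ copies of a short representative of $v$ then leaves a short representative of $a\hat u$. The main point is the bound on $b$. Section \ref{braid section} provides its two ingredients, and Section \ref{proof section} assembles them.

\section{A braid index inequality on $X^2$}\label{braid section}

The \emph{braid index} of an oriented link is the least number of strands in a braid whose closure is that link. By Yamada's theorem \cite{Yam87}, it is at most the number of Seifert circles in any diagram of the link.

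\subsection{Links in the $2$-skeleton}

\begin{lemma}\label{braid lemma}
Let $L\subset X^2-X^0$ be a piecewise smooth oriented link that meets $X^1$ in $M$ points. Suppose that every component meets $X^1$, and that at each point of $L\cap X^1$ the link passes from one square to a different square. Then $L$ has braid index at most $4M$.
\end{lemma}

\begin{proof}
We may take $X^0=\Z^3$. Let $\pi(x,y,z)=(x-z,y-z)$. The image $\pi(X^1)$ consists of the lines on which one of the two coordinates, or their difference, is an integer. These lines triangulate the plane. Each square of $X$ projects homeomorphically onto a union of two triangles. So each square has a diagonal dividing it into two \emph{halves}, each of which projects onto one triangle.

\textbf{Step 1: cutting $L$ into arcs.} The points of $L\cap X^1$ divide $L$ into $M$ arcs. The arcs in any one square are disjoint and properly embedded. Identify the square with a round disk so that its diagonal becomes a diameter, and isotope the arcs to straight chords, fixing their endpoints. Now each arc crosses the diagonal at most once.

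Hence $L$ meets the union of $X^1$ and the diagonals in $M'\leq2M$ points, which we call \emph{cut points}. After sliding them slightly along the edges and diagonals, we may assume that they have distinct projections. They divide $L$ into $M'$ arcs, each with interior in an open half.

\textbf{Step 2: stacking the arcs.} The open halves over a given open triangle are disjoint graphs of continuous functions, so they are totally ordered by the height $z$. Arcs in the same half have disjoint projections, except that they may not be compared by height; we order them arbitrarily. We can therefore number the arcs $1,\dots,M'$ so that, whenever two arcs lie over the same point of an open triangle, the higher arc has the larger number.

Parametrize $L$ so that it pauses at each cut point. Keeping $\pi$ fixed, replace the height by the function that equals $j$ on the $j$th arc and is linear during each pause. Linear interpolation between the old and new heights is an isotopy, by our choice of numbering.

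Now the $j$th arc lies in the plane $z=j$. All other points of the link in this plane lie on segments over cut points, and hence over edges of the triangulation. So we may replace each arc by any simple proper arc over the same triangle, at the same height and with the same endpoints, without changing the link type.

\textbf{Step 3: counting Seifert circles.} Choose a point $o_\Delta$ inside each triangle $\Delta$. Redraw each arc over $\Delta$ so that, in the direction of its orientation, the angle about $o_\Delta$ increases strictly and by less than $2\pi$ in total. Put these arcs in general position. Their projections form a diagram of $L$ with all crossings in open triangles.

At most $M'$ Seifert circles pass through the projection of a cut point. Any other Seifert circle lies in one open triangle $\Delta$, and the angle about $o_\Delta$ increases along it. It therefore meets a fixed generic ray from $o_\Delta$. Each arc over $\Delta$ meets this ray at most once, so the number of such circles in $\Delta$ is at most the number of arcs over $\Delta$. Altogether there are at most $2M'\leq4M$ Seifert circles.
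\end{proof}

The lemma also holds for a rectangular grid with unequal spacings, since a change of each coordinate carries such a grid to $X$.

\subsection{Annuli on a torus}

We use the following known results.

\begin{enumerate}
\item[(a)] (Bennequin \cite{Ben83}.) If the closure of a braid with $n$ strands and exponent sum $e$ is the oriented boundary of an embedded connected surface $S$, then $|e|\leq n-\chi(S)$.
\item[(b)] (Livingston \cite{Liv04}, Plamenevskaya \cite{Pla04}.) If the closure of such a braid is a knot $\omega$, then $e-n+1\leq2\tau(\omega)$. Applying this also to the mirror image gives $|e-2\tau(\omega)|\leq n-1$.
\item[(c)] (Ozsv\'ath--Szab\'o \cite{OS03}.) The invariant $\tau$ does not depend on the orientation of the knot, and changes sign under mirroring. For coprime $p,q\geq1$, we have $2\tau(T_{p,q})=(p-1)(q-1)$.
\item[(d)] (Van Cott \cite[Corollary 3]{VC10}, extending Hedden \cite{Hed09}.) If $K$ is nontrivial, $p\geq1$ and $q$ is coprime to $p$, then the cable $K_{p,q}$ satisfies
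$$|2\tau(K_{p,q})-2p\tau(K)-(p-1)q|\leq p-1.$$
\item[(e)] (Schubert \cite{Sch54}.) For the same $K$, $p$ and $q$, the bridge number of $K_{p,q}$ is at least $p$. Hence so is its braid index.
\end{enumerate}

A simple closed curve on $T$ in the class $p\lambda+q\mu$, with $p\geq1$, is the cable $K_{p,q}$. For any $p$ and $q$, two disjoint copies of such a curve on $T$, oriented in the same direction, have linking number $pq$.

\begin{lemma}\label{slope lemma}
Let $R\subset T$ be an annulus whose core $\omega$ represents $p\lambda+q\mu\neq0$. If the oriented link $\partial R$ has braid index $n$, then
$$|p|\leq n\quad\text{and}\quad|q-2p\tau(K)|\leq2n.$$
\end{lemma}

\begin{proof}
Present $\partial R$ as a closed braid with $n$ strands and exponent sum $e$. Its two components are closed braids with $n_1$ and $n_2$ strands, where $n_1+n_2=n$. Let $e_1$ and $e_2$ be their exponent sums. The components are oppositely oriented copies of $\omega$, so
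$$e=e_1+e_2-2pq.$$
By (a), $|e|\leq n$. By (b), $|e_i-2\tau(\omega)|\leq n_i-1$ for $i=1,2$. It follows that
\begin{equation}\label{framing}
|pq-2\tau(\omega)|\leq n-1.
\end{equation}

If $p=0$, then $|q|=1$ and the lemma holds. Otherwise, reversing $\omega$ if necessary, we may assume $p\geq1$. If $K$ is nontrivial, then $p\leq n_1\leq n$ by (e). Combining \eqref{framing} with (d) gives
$$|q-2p\tau(K)|\leq(n-1)+(p-1)\leq2n.$$

Suppose that $K$ is trivial, so $\tau(K)=0$. If $q=0$, then $p=1$ and the lemma holds. If $q\neq0$, then by (c) the left side of \eqref{framing} equals $p|q|-(p-1)(|q|-1)=p+|q|-1$. So $p+|q|\leq n$.
\end{proof}

\begin{remark}
For unknotted tori, no Floer homology is needed. Using (a) in place of (b) gives $|pq|\leq n+2\operatorname{genus}(T_{p,q})-1$, which is again $|p|+|q|\leq n$ when $pq\neq0$.
\end{remark}

\section{Proof of Theorem \ref{variant}}\label{proof section}

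We begin with two elementary facts about curves on a torus. The second combines \cite[Lemmas 4.1 and 4.2]{Vas25a}.

\begin{lemma}\label{cycles}
Let $w$ be primitive and $a\neq0$. Suppose a finite union $\Gamma$ of piecewise smooth closed curves on $T$ represents $aw$. Then $\length(\Gamma)\geq|a|\ell_w$, and every neighborhood of $\Gamma$ contains a simple closed curve representing $w$.
\end{lemma}

\begin{proof}
Put $\Gamma$ in general position and resolve its crossings compatibly with the orientation. This changes the length arbitrarily little, and produces disjoint simple closed curves near $\Gamma$ with total class $aw$. Disjoint essential simple closed curves on a torus are parallel. So the essential ones all represent $\pm w$, and there are at least $|a|$ of them.
\end{proof}

\begin{lemma}\label{duality}
Let $J\subset T$ be a finite graph, possibly with circle components. If $T-J$ contains no closed curve representing $v$, then $J$ contains a simple closed curve whose intersection number with $v$ is nonzero.
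\end{lemma}

\begin{proof}
Consider the exact sequence
$$H_1(T-J)\to H_1(T)\to H_1(T,T-J)\cong\Hom(H_1(J),\Z),$$
in which the second map is given by intersection numbers. The group $H_1(J)$ is generated by simple closed curves. If all of these have zero intersection number with $v$, then $v$ is represented by a cycle in $T-J$. By Lemma \ref{cycles}, it is then represented by a closed curve in $T-J$.
\end{proof}

Now let $T$ and $X$ be as in Theorem \ref{variant}. Put $J=T\cap X^2$ and $N=|T\cap X^1|$. A closed curve in $T-J$ lies in a single $3$-cell. So Lemma \ref{duality} gives a simple closed curve $\omega\subset J$ with
$$[\omega]=p\lambda+q\mu=a\hat u+bv,\qquad a\neq0.$$
We claim that $|b|\leq32N$.

\textbf{Case 1: $\omega$ misses $X^1$.} Then $\omega$ lies in a plane, and a parallel copy of $\omega$ on $T$ lies in a nearby parallel plane. Their linking number $pq$ is zero. Since $[\omega]\neq\pm v$, we get $[\omega]=\pm u$. If $u=\pm\mu$, then $\hat u=u$ by definition. If $u=\pm\lambda$, then $K$ is isotopic to the planar curve $\omega$, so $\tau(K)=0$ and $\hat u=\pm u$. In both cases $b=0$.

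\textbf{Case 2: $\omega$ meets $X^1$.} Replace each plane of $X$ by the two parallel planes at a small distance $\epsilon$ from it. We obtain a rectangular grid $Y$. It has a thin box around each edge of $X$, and a thin plate around each square of $X$.

For small $\epsilon$, the torus is transverse to $Y$. It meets the thin boxes in quadrilaterals, one for each vertex of $J$. It meets the plates in bands, one for each edge or circle of $J$. The points of $T\cap Y^1$ are the $4N$ corners of the quadrilaterals.

Let $R$ be the union of the quadrilaterals and bands corresponding to the vertices and edges of $\omega$. Since $\omega$ is simple, $R$ is an annulus with core $\omega$. Its boundary lies in $Y^2$ and meets $Y^1$ in at most $4N$ points. Each boundary component passes through a corner of each quadrilateral of $R$. At such a corner it changes squares, because the four branches of $T\cap Y^2$ there lie in four different squares of $Y$.

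By Lemma \ref{braid lemma}, $\partial R$ has braid index at most $16N$. By Lemma \ref{slope lemma},
$$|p|\leq16N\quad\text{and}\quad|q-2p\tau(K)|\leq32N.$$
If $v=\pm\mu$, then $|b|=|q-2p\tau(K)|$. If $v=\pm\lambda$, then $|b|=|p|$. This proves the claim.

Finally, add to $\omega$ a total of $|b|$ suitably oriented copies of a nearly shortest representative of $v$. The result represents $a\hat u$. By Lemma \ref{cycles},
$$\ell_{\hat u}\leq|a|\ell_{\hat u}\leq\length(\omega)+|b|\ell_v\leq\length(J)+32N\ell_v.$$
This proves Theorem \ref{variant}.

\section{Twisted embeddings of flat tori}\label{examples section}

In this section, we prove Theorem \ref{sharp} and Corollary \ref{guth}.

\subsection{The upper bound}

We have $D_v\leq\ell_v$ and, by Theorem \ref{pardon}, $D_v\lesssim A/\min\{\ell_u,\ell_v\}$. This settles the case $\ell_u<\ell_v$, and gives the first two terms of $B_g$ when $\ell_u\geq\ell_v$.

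Suppose $\ell_u\geq\ell_v$. If $A\leq\ell_u^2$, then $A/\ell_u\leq(A^2/\ell_u)^{1/3}$, and Theorem \ref{old} gives the third term. If $A>\ell_u^2$, then $D_v\leq\ell_v\leq\ell_u\leq(A^2/\ell_u)^{1/3}$ directly.

Up to sign, $u$ differs from $\hat u$ by at most $2g$ copies of $\pm v$. So Lemma \ref{cycles} gives $\ell_u\leq\ell_{\hat u}+2g\ell_v$, and Theorem \ref{main} gives the fourth term. This proves Theorem \ref{sharp}(1).

\subsection{Reduction to Lipschitz embeddings}

To prove Theorem \ref{sharp}(2), it suffices to construct a smooth embedding $f$ with $|df|\lesssim1$ that has the required marking, knot and lower bounds. Indeed, after scaling by a universal constant, $f$ is strictly short. The Nash--Kuiper theorem \cite{Nas54,Kui55} then gives $C^1$-isometric embeddings $f'$ arbitrarily close to $f$ in the uniform norm. The diameter of the image of any curve changes by at most $2\|f'-f\|_\infty$.

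If $f'$ is close enough to $f$, it lies in a product neighborhood of $f(T)$ and is homotopic to $f$ there. So $f'(T)$ is incompressible in this neighborhood, and hence isotopic in it to $f(T)$ \cite[Section 3]{Wal68}. Thus $f'$ has the same knot and marking as $f$.

Let $S^1$ and $D^2$ be the unit circle and the closed unit disk in $\mathbb{C}$. We use the standard solid torus
$$\iota:S^1\times D^2\to\mathbb{C}\times\R,\qquad\iota(\zeta,z)=\big((2+\operatorname{Re}z)\zeta,\ \operatorname{Im}z\big).$$
Write $T$ as the quotient of $\R^2$ by the lattice spanned by $u$ and $v$.

The case $\ell_u<\ell_v$ is easy. Write the points of $T$ as $sv+tu$ with $s,t\in\R/\Z$, so that $|\nabla s|=\ell_u/A$. For small $\epsilon$, the embedding
$$f=(A/\ell_u)\,\iota(e^{2\pi is},\epsilon e^{2\pi it})$$
has $|df|\lesssim1$. It is unknotted, with meridian $u$ and longitude $v$. Every representative of $v$ winds around the vertical axis, so $D_v\gtrsim A/\ell_u\geq B_g$.

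\subsection{The construction for $\ell_u\geq\ell_v$}\label{construction}

Scale $T$ so that $B_g=1$. Put $\ell=\ell_v$ and $h=A/\ell$. After changing the sign of $v$ if necessary, we can choose orthonormal coordinates in which
$$v=(0,\ell),\qquad u=(h,-k\ell),\qquad 0\leq k\leq\ell_u/\ell.$$
The four terms of $B_g$ are all at least $1$, which gives
\begin{equation}\label{hyp}
\ell\geq1,\qquad h\geq1,\qquad k\leq Ah,\qquad k\leq A+2g.
\end{equation}
In particular $1\leq h\leq A$. We will construct $f$ with $|df|\lesssim1$ so that the image of every non-contractible loop has diameter at least $1/2$.

\textbf{Step 1: the knot.} Let $m=k+h$, so that $m\leq2Ah$. If $m<8A$, let $p=1$. Otherwise let $p$ be the power of $2$ with $4A\leq m/p<8A$. Let $q$ be the least odd integer with $q\geq m/p$. Then $p$ and $q$ are coprime, and
\begin{equation}\label{pq}
1\leq p\leq h,\qquad 1\leq q\leq10A,\qquad h\leq pq-k<3h.
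\end{equation}
The torus knot $T_{p,q}$ has genus $(p-1)(q-1)/2$, and this is at most $g$. This is clear if $p=1$. If $p\geq2$, then $q\geq4A$, so by \eqref{hyp} and \eqref{pq},
$$(p-1)(q-1)\leq pq-q<k+3h-4A\leq2g.$$

\textbf{Step 2: coordinates on $T$.} Let $w=u+pqv=(h,(pq-k)\ell)$. By \eqref{pq}, $A\leq|w|\leq4A$. Write the points of $T$ as $s_0w+tv$ with $s_0,t\in\R/\Z$. Then
$$|\nabla s_0|=1/h\quad\text{and}\quad|\nabla t|=|w|/A\leq4.$$
Decompose $\nabla s_0=\sigma\nabla t+\eta$, where $\sigma\in\R$ and $\eta\perp\nabla t$. The vector $\eta$ is parallel to $w$ and satisfies $\eta\cdot w=1$. So $|\eta|=1/|w|\leq1/A$.

Let $I=[-1/4,1/4]\subset\R/\Z$. Fix a smooth function $\psi:\R/\Z\to\R$ with $\psi'=1$ on $I$ and $|\psi'|\leq2$ everywhere. Set
$$s=s_0-\sigma\psi(t).$$
Then $(s,t):T\to(\R/\Z)^2$ is a diffeomorphism isotopic to $(s_0,t)$, and $\nabla s=\eta+(1-\psi'(t))\sigma\nabla t$. Therefore
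\begin{equation}\label{grad}
|\nabla s|\leq3/h\ \text{ everywhere},\qquad|\nabla s|\leq1/A\ \text{ where }t\in I.
\end{equation}

\textbf{Step 3: the embedding.} Fix a smooth even function $\beta:\R/\Z\to[0,1/2]$ that is nonincreasing on $[0,1/2]$, vanishes outside $I$, and has $\beta(0)=1/2$. With $\epsilon=1/(10A)$, let
$$c(t)=\beta(t)+\epsilon\left(2+\cos2\pi t+\frac{i}{p}\sin2\pi t\right).$$
On $(0,1/2)$, the real part of $c$ has negative derivative and the imaginary part is positive. Also $c(-t)=\overline{c(t)}$, and $c'\neq0$ at $t=0$ and $t=1/2$. So $c$ is a smooth Jordan curve, oriented counterclockwise.

We have $|c|<1$, $\operatorname{Re}c\geq\epsilon$ and $|\operatorname{Im}c|\leq\epsilon/p$. Hence the closed disk $E$ bounded by $c$ lies in $D^2-\{0\}$ and in the sector $|\arg z|\leq1/p$. In particular, the rotations of $E$ by the $p$th roots of unity are disjoint. As $p$ and $q$ are coprime, the map
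$$G:\R/\Z\times E\to\R^3,\qquad G(s,z)=\iota(e^{2\pi ips},e^{2\pi iqs}z)$$
is an embedding of a solid torus. We define $f=G(s,c(t))$.

\textbf{Step 4: the marking.} Choose a real number $z_0$ with $c(1/2)<z_0<c(0)$. The core of the solid torus is $K=G(\R/\Z,z_0)$, which is $T_{p,q}$ or its mirror image. The curve $s=0$ has class $v$ and is a meridian. Let $\delta=\pm1$ be its linking number with $K$.

The curve $t=0$ has class $w$, and its image lies on the torus $|z|=c(0)$. It links the central circle $\iota(S^1\times\{0\})$ exactly $\delta q$ times. In its complement, $K$ shrinks radially to the central circle traversed $p$ times. So $w$ has linking number $\delta pq$ with $K$. It follows that $u=w-pqv$ has linking number zero with $K$, and is a longitude. Thus $u,v$ is a marking.

\textbf{Step 5: the Lipschitz bound.} By the chain rule,
$$|df|\lesssim p|\nabla s|+q|c(t)||\nabla s|+|c'(t)||\nabla t|.$$
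By \eqref{pq} and \eqref{grad}, the first term is at most $3$. The third term is $\lesssim1$. Where $t\in I$, the second term is at most $10A\cdot1\cdot A^{-1}=10$. Elsewhere $|c(t)|\leq4\epsilon$, so it is at most $10A\cdot4\epsilon\cdot3/h\leq12$. Hence $|df|\lesssim1$.

\textbf{Step 6: non-contractible loops.} Let $\gamma$ be a loop in the class $aw+bv\neq0$. The functions $s$ and $t$ have degrees $a$ and $b$ on $\gamma$.

If $a\neq0$, then $f(\gamma)$ winds around the vertical axis while staying at distance at least $1$ from it. So its diameter is at least $2$. If $b\neq0$, then $\gamma$ contains a point with $t=0$ and a point with $t=1/2$. Their images are at distances $1/2+3\epsilon$ and $\epsilon$ from the central circle. So $f(\gamma)$ has diameter at least $1/2$. This completes the proof of Theorem \ref{sharp}.

\subsection{Proof of Corollary \ref{guth}}

Apply Theorem \ref{sharp} with $g=0$, $A=1$, $\ell_u=|u|$ and $\ell_v=|v|$. A knot of Seifert genus zero is trivial, so the supremum in the corollary is $\sim B_0$. The first term of $B_0$ can be dropped because $|v|\geq1$. The third can be dropped by Remark \ref{compare}. The two remaining terms are those in the corollary.

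\begin{remark}
For embeddings with a fixed knot $K$ and $\ell_u\geq\ell_v$, the optimal bound is again $B_0$, with constants that depend on $K$. For the upper bound, let $g=|\tau(K)|$. If $\ell_u\geq4g\ell_v$, then $B_g\leq\sqrt2B_0$. Otherwise
$$(A\ell_v/\ell_u)^{1/2}\geq(4g)^{-1/2}\min\{\ell_v,A/\ell_v\},$$
so $B_g\leq2g^{1/2}B_0$. For the lower bound, run the construction of Section \ref{construction} with $g=0$, in which case $p=1$. Replace $\iota$ by a zero-framed tubular neighborhood of $K$, which is bi-Lipschitz equivalent to $\iota$.
\end{remark}

\appendix

\section{Proof of Theorem \ref{pardon}}\label{appendix}

The argument is Pardon's \cite{Par11}, as adapted in \cite[Section A.2]{Vas25a}. We run it on the cubical lattice. As before, we may assume that $T$ is smooth. Put $\ell_0=\min\{\ell_u,\ell_v\}$.

\begin{lemma}\label{sphere}
Let $S$ be a piecewise smooth sphere transverse to $T$. If $\length(S\cap T)<\ell_0$, then every component of $S\cap T$ is inessential on $T$.
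\end{lemma}

\begin{proof}
Otherwise, some essential component $\gamma$ bounds a disk in $S$ whose interior contains only inessential components. Cut this disk along $T$. The piece adjacent to $\gamma$ lies on one side of $T$, and shows that $[\gamma]$ is trivial on that side. So $[\gamma]$ is $\pm u$ or $\pm v$, contradicting the length bound.
\end{proof}

\begin{lemma}\label{bubble}
Suppose $T$ is transverse to $X$ and $2\length(T\cap X^2)<\ell_0$. Then some $3$-cell of $X$ contains a representative of $v$.
\end{lemma}

\begin{proof}
Call a subsurface of $T$ \emph{full} if it has a component of genus one. Such a component contains two curves crossing once, and hence a representative of every class in $H_1(T)$.

Let $\Omega$ be a rectangular box made of $3$-cells, with $T\cap\Omega$ full. Let $P\subset X^2$ be a rectangle dividing it into two smaller boxes. We show that $T$ meets one of the smaller boxes in a full subsurface. Starting from a box containing $T$ and repeating this step proves the lemma.

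The set $P\cap T$ consists of arcs and circles. Fix a point of $P-T$. Each arc cuts off a disk of $P$ that misses this point, and any two of these disks are nested or disjoint. Number the arcs $\alpha_1,\dots,\alpha_m$ and their disks $E_1,\dots,E_m$ so that $E_i\subset E_j$ implies $i\leq j$.

For $0\leq i\leq m$, let $\Omega_i$ be the ball obtained from $\Omega$ by removing a thin regular neighborhood of $E_1\cup\dots\cup E_i$. Let $\Omega_{m+1}$ be the pair of balls obtained by removing a thin neighborhood of $P$. Put $\Sigma_i=T\cap\Omega_i$. The boundary of $\Sigma_i$ runs alongside $T\cap X^2$, at most twice along each part of it. So its length is less than $\ell_0$ if the neighborhoods are thin enough. By Lemma \ref{sphere}, all boundary curves of every $\Sigma_i$ are inessential.

Up to isotopy, $\Sigma_i$ is obtained from $\Sigma_{i-1}$ by cutting along some circles and then, if $i\leq m$, along the arc $\alpha_i$. Suppose $\Sigma_{i-1}$ is full. The circles are inessential and hence separating, so cutting along them leaves a full subsurface $\Sigma'$.

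If $\Sigma_i$ were not full, it would be planar. Its homology would be generated by its boundary curves, and so would map to zero in $H_1(T)$. But $\Sigma'$ is obtained from $\Sigma_i$ by adding at most one band. So the image of $H_1(\Sigma')$ would have rank at most one, which is impossible. By induction $\Sigma_{m+1}$ is full, as required.
\end{proof}

If $D_v>0$, apply Lemma \ref{translation} with $r=D_v/2$. No $3$-cell contains a representative of $v$, so Lemma \ref{bubble} gives
$$\ell_0\leq2\length(T\cap X^2)\leq36A/D_v.$$
This proves Theorem \ref{pardon}.

\end{document}
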